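\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\bK}{\mathbf K}\newcommand{\bY}{\mathbf Y}\newcommand{\bF}{\mathbf F}\newcommand{\bE}{\mathbf E}\newcommand{\bQ}{\mathbf Q}
\newcommand{\Db}{\mathrm D^b}\newcommand{\HH}{\mathrm{HH}}\newcommand{\NS}{\mathrm{NS}}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Pic}{Pic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}

\title{Hyperholomorphic kernels with prescribed Mukai vector: existence and uniqueness in every deformation type}
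\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a deformation type of hyperk\"ahler manifolds with $b_2\ge5$. We show that every primitive isotropic vector of positive rank in a fixed congruence class of the extended Mukai lattice is realized by a twisted hyperholomorphic Fourier--Mukai kernel. On a projective manifold the kernel is unique, and its fibers exhaust the stable bundles with these invariants. As applications, we identify the bundle of Hartlieb--Shah with that of Markman, and we prove that the autoequivalences of any projective hyperk\"ahler manifold with $b_2\ge 5$ act on its extended Mukai lattice through an arithmetic group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By work of Mukai \cite{Muk}, two-dimensional moduli spaces of stable sheaves on a K3 surface are governed by isotropic vectors in the Mukai lattice, and their universal sheaves give derived equivalences. In higher dimensions, the role of these universal sheaves is played by hyperholomorphic vector bundles on products $X\times Z$. Markman constructed such bundles $\mathcal U^{[n]}$ in the $\mathrm{K3}^{[n]}$ case \cite{Mar24}, and Donovan--Wang--Zhang did so for generalized Kummer type \cite{DWZ}. Developing an idea of Kapustka--Kapustka \cite{KK}, Hartlieb--Shah obtained such bundles in the $\mathrm{K3}^{[n]}$ and OG10 cases by convolving the Poincar\'e sheaves of two transverse Lagrangian fibrations with integral fibers \cite[Theorem 1.3]{HS}.

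Each of these constructions starts from an explicit geometric model. It is also not evident that different constructions agree: Hartlieb--Shah ask whether their bundle is a deformation of Markman's \cite[Question 1.6]{HS}. The aim of this paper is an existence and uniqueness theorem that needs no model.

We normalize the Beauville--Bogomolov--Fujiki form $q=(\ ,\ )$ to be integral and even, and put
\[\widetilde H(Z,\Z)=\Z e\oplus H^2(Z,\Z)\oplus\Z f,\]
where $e,f$ are isotropic and $(e,f)=-1$. A twisted vector bundle $E$ of rank $r$ has two invariants which depend only on $\mathbb P(E)$. They are the \emph{twisting class} $b(E)\in H^2(Z,\Q/\Z)$ and the class $\kappa(E)\in H^*(Z,\Q)$, equal to $c_1/r$ and $\ch\cdot\exp(-c_1/r)$ when $E$ is untwisted. We call $E$ \emph{isotropic} if $\kappa(E)\sqrt{\mathrm{td}_Z}=r$. A K\"ahler class is \emph{generic} if its twistor family has a member with trivial Picard group; a very general class is generic. Hyperholomorphic kernels are defined in Definition \ref{def:kernel}.

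\begin{theorem}[Section \ref{sec:main}]\label{thm:main}
For each deformation type with $b_2\ge5$ there is an integer $m>0$ with the following property. Let $Z$ be a hyperk\"ahler manifold of this type with a generic K\"ahler class $\omega$. Let $v=ke+\lambda+sf\in\widetilde H(Z,\Z)$ be any primitive isotropic vector with $k>0$ and $v\equiv f\pmod m$.
\begin{enumerate}
\item There are a hyperk\"ahler manifold $X$ of the same type and a hyperholomorphic kernel $\cQ$ on $X\times Z$ whose fibers $\cQ_x$ are $\omega$-stable and isotropic, with $b(\cQ_x)=\lambda/k$.
\item If $Z$ is projective, then so is $X$, and $\cQ$ induces a twisted derived equivalence. Up to a line bundle, every $\omega$-stable isotropic twisted bundle with twisting class $\lambda/k$ is a fiber of $\cQ$. The pair $(X,\mathbb P(\cQ))$ is unique up to isomorphism.
\end{enumerate}
\end{theorem}

The vector $v$ need not be algebraic. Some condition on it is necessary, since a K3 surface has no slope-stable bundle with Mukai vector $(r,0,0)$. We do not determine the best $m$. The uniqueness holds with no congruence condition (Theorem \ref{thm:unique}), and this answers the question of Hartlieb--Shah.

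\begin{theorem}[Section \ref{sec:markman}]\label{thm:markman}
In the $\mathrm{K3}^{[n]}$ case, the bundle of rank $n!k^n$ of \cite[Theorem 1.3]{HS} is deformation equivalent along diagonal twistor lines to Markman's bundle $\mathcal U^{[n]}$, where $\mathcal U$ has rank $k$.
\end{theorem}

Having a whole congruence class of vectors determines the action of autoequivalences up to finite index.

\begin{theorem}[Section \ref{sec:arith}]\label{thm:arith}
Let $Z$ be a projective hyperk\"ahler manifold with $b_2\ge5$. There is a finite index subgroup of the group of Hodge isometries of $\widetilde H(Z,\Z)$ all of whose elements are induced by autoequivalences of $\Db(Z)$.
\end{theorem}

For K3 surfaces the exact image is known \cite{HMS}. For certain Hilbert schemes, see Taelman \cite{Tae} and Beckmann \cite{Bec}. The proofs of Theorems \ref{thm:main} and \ref{thm:arith} use the SYZ theorem, which says that nef isotropic line bundles are semiample. It was known for the four known types, and is proved in general in the recent preprints \cite{EM,OAI}.

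Existence rests on the following form of \cite[Theorem 1.3]{HS}, with no hypothesis on the deformation type or the singular fibers. A \emph{relative kernel} is a fiberwise Fourier--Mukai kernel defined outside codimension two in the base (Definition \ref{def:rel}). These always exist (Proposition \ref{prop:rel}).

\begin{theorem}[Section \ref{sec:free}]\label{thm:conv}
Let $Y$ be a projective hyperk\"ahler manifold of Picard rank two with two Lagrangian fibrations $\pi_i\colon Y\to B_i$. Let $(X,K_1)$ and $(Z,K_2)$ be relative kernels for $\pi_1$ and $\pi_2$. Then $K_1,K_2$ extend to Cohen--Macaulay sheaves on $X\times_{B_1}Y$ and $Y\times_{B_2}Z$ which induce equivalences $\Db(X)\simeq\Db(Y)\simeq\Db(Z)$. Their convolution is a hyperholomorphic kernel.
\end{theorem}

Our strategy reverses that of \cite{KK,HS}, where the Poincar\'e sheaves are the input. We first obtain the convolution only as a reflexive sheaf. A curvature argument shows that it is hyperholomorphic, using just the part of $c_2$ that is visible in codimension one. Its singular locus is then trianalytic. We show that this locus is empty by transporting the twistor deformation to a noncommutative deformation of $Y$.

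\subsection{Outline of the paper}
Section \ref{sec:back} collects background, and Section \ref{sec:rel} constructs relative kernels. Sections \ref{sec:conv} and \ref{sec:free} prove Theorem \ref{thm:conv}. Section \ref{sec:main} proves Theorem \ref{thm:main}, and Section \ref{sec:app} contains the applications.

\section{Background}\label{sec:back}

Hyperk\"ahler manifolds are compact and irreducible, of dimension $2n$, with symplectic form $\sigma$. We use the global Torelli theorem, the surjectivity of the period map, and the fact that the monodromy group has finite index in $O(H^2)$; see \cite{Mar11}. The K\"ahler cone is cut out of the positive cone by MBM classes. If $b_2\ge 5$, primitive MBM classes satisfy $-C\le q<0$ for a constant $C$ depending only on the deformation type \cite{AV}.

\subsection{Trianalytic subsets}
Fix a hyperk\"ahler metric. A closed subset is \emph{trianalytic} if it is analytic for every complex structure of the twistor sphere. It is then a finite union of locally closed hyperk\"ahler submanifolds. The components of an effective cycle with $SU(2)$-invariant class are trianalytic \cite{Ver95,Ver97}. We call a subvariety \emph{symplectic} if $\sigma$ is nondegenerate at its general point.

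The base $B$ of a Lagrangian fibration $\pi\colon X\to B$ is taken normal and projective. All fibers are isotropic of pure dimension $n$ \cite{Mat}. In particular $\pi$ is universally open, so every component of a fiber product of such maps dominates $B$.

\begin{lemma}\label{lem:tri}
A proper trianalytic subset of $X$ contains no fiber of $\pi$. A symplectic subvariety of a fiber is a point. A symplectic subvariety of $X\times X$ contained in $X\times_BX$ has dimension at most $2n$, with equality only if it dominates $B$.
\end{lemma}
\begin{proof}
An isotropic subvariety of a symplectic manifold has at most half its dimension. Apply this to the strata in the first statement, and to the general fiber over $B$ in the other two.
\end{proof}

\subsection{Hyperholomorphic kernels}
Write $\Delta(E)=c_2(\mathcal End\,E)$. If a twisted bundle $E$ is slope-stable and $\Delta(E)$ is $SU(2)$-invariant, then the trace-free curvature of its Hermite--Einstein connection is $SU(2)$-invariant, and $E$ deforms over the twistor line \cite{Ver96,Per}. For a bundle $V$ with a unitary connection of $SU(2)$-invariant curvature, Verbitsky proved \cite[Corollary 8.1 and Theorem 4.2A]{Ver96}:
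\begin{itemize}
\item[(V1)] $\dim H^i(V)$ is constant on the twistor line;
\item[(V2)] $\bar\sigma^j\colon H^{n-j}(V)\to H^{n+j}(V)$ is an isomorphism.
\end{itemize}

\begin{definition}\label{def:kernel}
Let $X,Z$ be deformation equivalent. A twisted vector bundle $\cQ$ on $X\times Z$ is a \emph{hyperholomorphic kernel} if the following hold.
\begin{enumerate}
\item The fibers $\cQ_x$ are simple, and $\Ext^*(\cQ_x,\cQ_{x'})=0$ for $x\neq x'$.
\item There is a Hodge similitude $\psi\colon H^2(X,\Q)\to H^2(Z,\Q)$ such that $\Delta(\cQ)$ is invariant under $\mathfrak{so}(H^2(X))$, acting diagonally through $\psi$.
\item $\cQ$ is stable for $\omega+\psi(\omega)$, for some generic K\"ahler class $\omega$ with $\psi(\omega)$ K\"ahler.
\end{enumerate}
\end{definition}

The fibers are then Hermite--Einstein and simple, hence $\psi(\omega)$-stable. If $Z$ is projective, so is $X$, by the projectivity criterion. In that case (i) says that $\cQ$ induces a twisted derived equivalence.

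\begin{proposition}[{\cite[Section 5]{Mar24}, \cite[Theorem 2.3]{KK}}]\label{prop:deform}
Let $\cQ$ be a hyperholomorphic kernel on $X\times Z$. Let $\rho\colon H^2(Z,\Z)\to H^2(Z_1,\Z)$ be a parallel transport operator, and $\omega_1$ a generic K\"ahler class on $Z_1$. Then $\cQ$ deforms, along a chain of diagonal twistor lines inducing $\rho$, to a hyperholomorphic kernel on some $X_1\times Z_1$ with $\omega_1$-stable fibers.
\end{proposition}
\begin{proof}
We recall the argument, which does not depend on the deformation type. Join the twistor lines of $\psi(\omega)$ and $\omega_1$ in the marked moduli space by a chain of twistor lines whose nodes have trivial Picard group. At a node, both K\"ahler cones are the positive cones. The bundle there has no subsheaf of intermediate rank, so it is stable for every K\"ahler class. By (ii) it continues along the next line. Condition (i) persists by (V1).
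\end{proof}

\subsection{Extended Mukai lattices}
The subalgebra of $H^*(X,\Q)$ generated by $H^2$ is the trace-free part of $\mathrm{Sym}^n\widetilde H(X,\Q)$. Up to scalars, the point class is $f^n$, and $\exp(\beta)$ is $(\exp(\beta)e)^n$. Here $\exp(\beta)$ is the isometry
\[e\mapsto e+\beta+\tfrac12q(\beta)f,\qquad x\mapsto x+(x,\beta)f\quad(x\in H^2),\qquad f\mapsto f.\]
A derived equivalence conjugates the Looijenga--Lunts--Verbitsky algebras $\mathfrak{so}(\widetilde H)$. It acts on this subalgebra as a multiple of $\mathrm{Sym}^ng$, for a Hodge similitude $g$ which is unique up to scalars \cite[Section 4]{Tae}. We say that it \emph{induces} $g$. Hence the fibers of a locally free kernel $\cQ$ of rank $r$ are isotropic, and $g(f)$ is proportional to $\exp(c_1(\cQ_x)/r)e$.

The projection of $\sqrt{\mathrm{td}}$ to the subalgebra is a multiple of $(e+r_0f)^n$, where $r_0\in\Q$ depends only on the deformation type \cite[Section 3]{Bec}.

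\section{Relative kernels in codimension one}\label{sec:rel}

Let $Y$ be projective of Picard rank two, with a Lagrangian fibration $\pi\colon Y\to B$ and corresponding primitive nef isotropic class $\eta$. An open set is \emph{big} if its complement has codimension at least two. For a big open set $B'\subset B$, a prime denotes restriction over $B'$.

\begin{definition}\label{def:rel}
A \emph{relative kernel} for $\pi$ consists of a projective manifold $X$ of Picard rank two, deformation equivalent to $Y$, with a Lagrangian fibration $\pi_X\colon X\to B$, and of a maximal Cohen--Macaulay sheaf $K$ on $X'\times_{B'}Y'$ for some big smooth $B'$. We require that $K$ induce an equivalence $\Db(X')\simeq\Db(Y')$. We also require that, over general points of $B$, the restrictions $K_x$ and $K^y$ to the fibers be slope-stable, projectively flat vector bundles.
\end{definition}

Such a $K$ is flat over both factors. If $X=Y$, its transpose is again a relative kernel.

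Choose $\ell\in H^2(Y,\Z)$ with $(\ell,\eta)$ positive and minimal. It restricts to a polarization on the smooth fibers. Let $d$ be the exponent of the kernel of the associated isogeny $\varphi_\ell$.

\begin{proposition}\label{prop:rel}
Let $L$ be ample on $Y$. Let $\alpha\equiv1$ and $\gamma\equiv0\pmod{2d}$, with $\gamma\ne0$ and $\alpha$ prime to $N=\gamma\cdot(L,\eta)$. Then there is a relative kernel $(X,K)$ such that $\chi(K_x)=\pm\alpha^n$ and the Mukai vector of $K_x$ is proportional to $(\alpha f+\gamma\eta)^n$. If $\alpha=1$, then $X=Y$.
\end{proposition}

\begin{proof}
\emph{Step 1: the smooth fibers.} Put $\gamma'=\gamma\cdot(\ell,\eta)$. Let $F$ be a smooth fiber with an origin $o$ and period lattice $H$, and let $H^\#$ be the $\ell$-dual lattice. Consider the simple, projectively flat Hermitian bundles on $F$ with $c_1/\mathrm{rk}=\mu:=\alpha\ell/\gamma'$.

By the Appell--Humbert description, they correspond to irreducible unitary projective representations of $H$ with multiplier $e^{\pi i\mu}$. These are classified by their central semicharacters on
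\[\{h\in H:\mu(h,H)\subset\Z\}=\gamma'H^\#.\]
The bundles are stable for every polarization, and two distinct ones have no $\Ext$ groups between them. Their rank is $|\gamma'|^n/\chi(\ell|_F)$, so
\begin{equation}\label{eq:hilb}\chi(E\otimes L^t)=\pm(\alpha+Nt)^n.\end{equation}
Their Mukai vector on $Y$ is a multiple of $\exp(\mu)\eta^n$, hence of $(\alpha f+\gamma\eta)^n$.

Since $\mu$ is even on $\gamma'H^\#$, the trivial semicharacter defines a bundle $E_o$. The formula
\[E(o-\gamma'a)=E_o\otimes\varphi_\ell(a)\]
gives a bijection $x\mapsto E(x)$ from $F$ to our set of bundles. Translation by $w$ takes $E(x)$ to $E(x+\alpha w)$. Replacing $o$ by $o+w$ replaces $E(x)$ by $E(x+(\alpha-1)w)$.

Suppose first that $\ell$ is the class of a line bundle. The origins for which it is symmetric differ by $2d$-torsion points, so they all give the same $E(x)$. This construction is algebraic in families, since $E_o$ is a direct summand of $[\gamma']_*\ell^{\alpha\gamma'}$.

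In general, let $Y_t$ be the Tate--Shafarevich family. It is obtained by regluing $Y$ with the time $t$ flows of a cocycle of vertical Hamiltonian vector fields. Its members are hyperk\"ahler, with periods $\sigma+t\eta$ \cite{Aba,SV}. The class $\ell$ is algebraic on $Y_{t_0}$ for $t_0=-(\sigma,\ell)/(\eta,\ell)$. For $t\in\Q t_0$, an Eichler transvection gives a Hodge isometry $H^2(Y_t,\Q)\simeq H^2(Y,\Q)$, so $Y_t$ is projective of Picard rank two.

Now $Y$ is the regluing of $Y_{t_0}$ for time $-t_0$, and translations act on our bundles through multiplication by $\alpha$. So the bundles on the smooth fibers of $Y$ are parametrized by the smooth fibers of $X:=Y_{(1-\alpha)t_0}$.

The values of \eqref{eq:hilb} have no common factor. Hence the projective moduli space $\mathfrak M$ of Gieseker semistable sheaves on $Y$ with this Hilbert polynomial is fine and consists of stable sheaves. The map $X\dashrightarrow\mathfrak M\times B$ is meromorphic, as one sees locally over $B$ from $Y_{t_0}$. Let $M$ be the closure of its image, which is birational to $X$. Choose a big smooth $B'$ over which the fibers of $M$ have dimension $n$ and $d\pi$ has rank at least $n-1$. The second condition can be met by generic smoothness.

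\emph{Step 2: for $b\in B'$ and $E'\in M_b$, the set $\Gamma$ of $E\in M_b$ with $\Ext_Y^*(E,E')\ne0$ has dimension at most one.} We adapt a support estimate of Arinkin \cite{Ari}. Let $F=\pi^{-1}(b)$, and let $G\subset\mathrm{Aut}^0(F)$ be the Zariski closure of the Hamiltonian flows defined by $T_b^*B$. It is connected and commutative, and its orbits have dimension at least $n-1$. Write $t_g$ for the action, and $\xi_g=t_g^*L\otimes L^{-1}$. For $E\in M_b$ and $g\in G$ we have
\begin{equation}\label{eq:theta}t_g^*E\in M_b,\qquad t_{Ng}^*E\simeq E\otimes\xi_g^{\alpha}.\end{equation}
Indeed, this holds on smooth fibers. A flow extends to the nearby fibers, so it holds for flows by continuity. It is also a Zariski closed condition on $g$.

As $E$ is simple, the isomorphisms in \eqref{eq:theta} form an algebraic line bundle $N_E$ on $G$. Let $E\in\Gamma$. The Koszul resolution of $\cO_F$ shows that some $V=\Ext^i_F(E,E')$ is nonzero. By \eqref{eq:theta}, $V\otimes\cO_G\simeq V\otimes N_E^{-1}\otimes N_{E'}$. So $N_E=N_{E'}$ modulo torsion.

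For any $E\in M_b$, let $p\colon G\to A$ be the orbit map onto a closed orbit in its support. Then $A$ is an abelian variety of dimension at least $n-1$. Translating \eqref{eq:theta} by $g$ and restricting to a point of $A$ gives $N_{t_g^*E}=N_E\otimes p^*\xi_g^{\pm\alpha}$ modulo torsion. Now $L|_A$ is ample, and $\Pic^0(A)\to\Pic(G)$ has countable kernel. Hence $\{g:t_g^*E\in\Gamma\}$ has codimension at least $n-1$ in $G$. The set $\{(g,E):t_g^*E\in\Gamma\}\simeq G\times\Gamma$ therefore has dimension at most $\dim G+1$.

\emph{Step 3: the equivalence.} By Steps 1 and 2, the locus in $M'\times M'$ where $\Ext^*\neq0$ has dimension at most $2n$. A sheaf in $M'$ determines its image in $B$, also to first order, so the Kodaira--Spencer maps are injective. These are the inputs of the argument of \cite[Section 6]{BM} and \cite[Sections 6--7]{BKR}, which we recall.

Let $\Phi$ be the functor given by the universal sheaf, and $\Psi$ its left adjoint. Off the diagonal, stability and Serre duality show that the kernel of $\Psi\Phi$ has homological dimension at most $2n-2$. So it vanishes there by the intersection theorem. Injectivity of the Kodaira--Spencer map gives $H^0(\Psi\Phi\cO_x)=\cO_x$. By \cite[Corollary 5.3]{BKR}, $M'$ is smooth and $\Phi$ is fully faithful. Since $\omega_{Y'}$ is trivial, $\Phi$ is an equivalence and $\omega_{M'}$ is trivial.

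Thus $X'\dashrightarrow M'$ is an isomorphism in codimension one. Because $X$ has Picard rank two, the transform of a relatively ample divisor on $M'$ is relatively ample on $X'$. So $X'\simeq M'$. Let $K$ be the universal sheaf.

The non-Cohen--Macaulay locus of the pure sheaf $K_x$ has dimension at most $n-2$. It is $G$-invariant by \eqref{eq:theta}, hence empty. Finally, on a smooth fiber, Step 1 shows that $[\gamma']^*K^y$ is a sum of copies of one line bundle. So $K^y$ is projectively flat and polystable. It is simple because the transpose of $K$ is an equivalence.
\end{proof}

\section{The convolution}\label{sec:conv}

In this section and the next we work in the setting of Theorem \ref{thm:conv}. The sum $\eta_1+\eta_2$ of the two isotropic classes is ample, so $(\pi_1,\pi_2)$ is finite. Put $Y_i=\pi_i^{-1}(B_i')$, and regard $K_2$ as a kernel from $Y_2$ to $Z'$. Let $\bar K_i$ be the direct image of $K_i$ on the whole fiber product. It is coherent and satisfies Serre's condition $S_2$.

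On $X'\times Z'$, the convolution $K_2\circ K_1$ is the finite direct image of the Cohen--Macaulay sheaf $K_1\otimes K_2$, of dimension $4n$. So it is a vector bundle, of rank $r$ say. Let $\cQ$ be its reflexive extension to $X\times Z$. Let $S$ be the locus where $\cQ$ is not locally free, which has codimension at least three.

For general fibers $F\subset X$ and $F'\subset Z$ we have
\begin{equation}\label{eq:split}\cQ|_{F\times F'}=\bigoplus_yK_1^y\boxtimes K_{2,y},\end{equation}
where $y$ runs through a fiber of $(\pi_1,\pi_2)$. The summands are stable, projectively flat and pairwise nonisomorphic, with the same Chern character. For general $x$ we have $\mathrm{End}(\cQ_x|_{Z'})=\mathrm{End}(K_{1,x}|_{Y_2})=\C$, because $Y_2$ meets each fiber of $\pi_1$ in a big open set. The same holds for $\cQ^z|_{X'}$ with $z$ general.

\subsection{The mixed component of the discriminant}
Let $\psi\colon H^2(X,\Q)\to H^2(Z,\Q)$ correspond, through $q$, to the K\"unneth component of $\Delta(\cQ)$ in $H^2(X)\otimes H^2(Z)$.

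\begin{proposition}\label{prop:psi}
The map $\psi$ is a Hodge similitude with positive multiplier, and $\psi(\eta_X)\in\Q\eta_Z$.
\end{proposition}
\begin{proof}
Recall that $\HH^2=H^0(\wedge^2T)\oplus H^1(T)\oplus H^2(\cO)$. Restriction from $X$ to $X'$ is injective on the first two summands because $X'$ is big. It is injective on the third because $X'$ contains the preimage of a complete curve in $B_1'$, which has dimension $n+1$ and so is not isotropic. The same holds for $Y_i$ and $Z'$.

The two adjoints of $\bar K_1$ have the same kernel $R_1$. The unit and counit give maps
\begin{equation}\label{eq:unit}\cO_\Delta\to R_1\circ\bar K_1\to\cO_\Delta\end{equation}
which are isomorphisms over $B_1'$. Their composite is therefore a nonzero scalar, which we normalize to be $1$. Inserting the action of $w\in\HH^2(Y)$ in the middle gives a class $w_X\in\HH^2(X)$. Over $B_1'$, this is the class corresponding to $w$ under the equivalence $K_1$. Hence $w\mapsto w_X$ is injective, and so bijective. Define $w\mapsto w_Z$ in the same way. Then $w_X$ and $w_Z$ have the same image in $\Ext^2_{X'\times Z'}(\cQ,\cQ)$. Up to signs, which we absorb in the notation, these images are contractions with the exponential of the Atiyah class \cite{Tod}.

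Write $\psi=\psi^{1,1}+c\,\sigma_X\otimes\bar\sigma_Z+\bar c\,\bar\sigma_X\otimes\sigma_Z$ as a tensor. Take $w_Z=\bar\sigma_Z$ and compare traces on $\{x\}\times Z'$. One side gives $r\bar\sigma_Z$. The other is the contraction of $\ch_2(\cQ)$ with the bivector part of $w_X$, a multiple of $c\,\bar\sigma_Z$. Thus $c\ne0$.

Let $V\subset\HH^2(Y)$ be the subspace on which both bivector parts vanish, so that $\dim V\ge b_2-2$. For $w\in V$, let $u_X,u_Z$ be the components in $H^1(T)$. If both vanish, taking traces shows that $w=0$. The contraction of $u_X+u_Z$ with the trace-free Atiyah class vanishes, and hence so does its contraction with $\Delta(\cQ)$ on $X'\times Z'$. Two K\"unneth components of this identity read
\[c\,(u_X\lrcorner\sigma_X)\otimes\bar\sigma_Z+(1\otimes u_Z)\psi^{1,1}=0,\qquad
\bar c\,\bar\sigma_X\otimes(u_Z\lrcorner\sigma_Z)+(u_X\otimes1)\psi^{1,1}=0.\]
By the injectivity of restriction, they hold on $X\times Z$.

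As $c\neq0$, the equality $u_X=0$ forces $u_Z=0$. So $V\to H^1(T_X)$ is bijective. The classes $u_X,u_Z$ act on $H^2$ by skew endomorphisms, and the two equations say that $\psi u_X=u_Z\psi$. Therefore $\psi^t\psi$ commutes with all of $H^1(T_X)$. It acts on $\sigma_X$ by a positive scalar, so it equals that scalar.

Finally, $\Delta(\cQ)$ vanishes on $F\times F'$ by \eqref{eq:split}. This gives $(\psi\eta_X,\eta_Z)=0$, and $Z$ has Picard rank two.
\end{proof}

Change the sign of $\psi$ if necessary, so that $\psi(\eta_X)$ is nef.

\begin{lemma}\label{lem:stable}
For $\omega$ in a nonempty open set of K\"ahler classes, $\psi(\omega)$ is K\"ahler and $\cQ$ is stable for $\omega+\psi(\omega)$.
\end{lemma}
\begin{proof}
This is the usual argument with suitable polarizations; compare \cite{Bot,HS}. Choose $L_X$ ample with $\psi(L_X)$ ample, by adding a multiple of $\eta_X$. Put $H=\eta_X+\psi\eta_X$ and $A=L_X+\psi L_X$. For a saturated subsheaf $G\subset\cQ$ of intermediate rank, put $\xi=r\,c_1(G)-\mathrm{rk}(G)c_1(\cQ)$.

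The numbers $\xi H^jA^{4n-1-j}$ have bounded denominators and are bounded above independently of $G$. They vanish for $j>2n$. For $j=2n$ they are negative. Otherwise $G$ would restrict to a partial sum in \eqref{eq:split} which is invariant under monodromy, contradicting the irreducibility of $Y$. So $\cQ$ is stable for $H+\epsilon A$, for all small $\epsilon>0$.

By the Fujiki relation, the sign of $\xi\cdot(\omega+\psi\omega)^{4n-1}$ is that of $(\xi_X+\psi^{-1}\xi_Z,\omega)$. This sign is unchanged if we rescale $\omega$ or add a small transcendental $(1,1)$-class.
\end{proof}

\subsection{The curvature}
Fix $\omega$ as in Lemma \ref{lem:stable}. Give $X$ and $Z$ hyperk\"ahler structures whose triples of K\"ahler classes correspond under $\psi$. Let $I$ be the given complex structure, with class $\omega$ on $X$, and let $J$ be an orthogonal one.

By Bando--Siu \cite[Theorem 3]{BS}, $\cQ$ has a Hermite--Einstein connection off $S$ with square-integrable curvature. The trace of the curvature is a smooth harmonic form. Let $\Theta$ be the trace-free part. The next argument refines the energy comparison of \cite{Ver96}.

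\begin{proposition}\label{prop:curv}
The form $\Theta$ is $SU(2)$-invariant, and $S$ is trianalytic. For no complex structure of the twistor sphere does the resulting twisted holomorphic bundle extend as a bundle across a point of $S$.
\end{proposition}
\begin{proof}
Write $\Theta=\Theta_X+\Theta_m+\Theta_Z$, with $\Theta_m$ the mixed part. The Hermite--Einstein equation says that $\Lambda_I\Theta_X=-\Lambda_I\Theta_Z=:\nu$. Also $\Lambda_J\Theta_X=\Lambda_J\Theta_Z=0$, since $\Theta$ has type $(1,1)$ for $I$.

As $S$ has real codimension at least six, the integrable form $\tr(\Theta\wedge\Theta)$ is a closed current. It represents a multiple of $\Delta(\cQ)$. For $P=I,J$, consider
\[e_P=\frac1{(2n-1)!^2}\int\tr(\Theta\wedge\Theta)\wedge\omega_{P,X}^{2n-1}\wedge\omega_{P,Z}^{2n-1}.\]
This depends only on the mixed component of $\Delta(\cQ)$, which is $SU(2)$-invariant by Proposition \ref{prop:psi}. So $e_I=e_J$. On the other hand, only $\tr(\Theta_m^2)+2\tr(\Theta_X\Theta_Z)$ contributes to the integral. With the inner product $-\tr(ab)$ on skew-Hermitian matrices, we get
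\[e_I=\|\Theta_m\|^2+2\|\nu\|^2,\qquad e_J=\langle\Theta_m,J\Theta_m\rangle\le\|\Theta_m\|^2.\]
Hence $J\Theta_m=\Theta_m$.

Let $\zeta\in\wedge^2T^{0,1}_{J,z}Z$, and view $\Theta_Z(\zeta)$ as an endomorphism of $\cQ^z$. Since $\Theta_m$ has type $(1,1)$ for $J$, the Bianchi identity $d_X\Theta_Z+d_Z\Theta_m=0$ shows that $\nabla_J^{0,1}$ kills this endomorphism. But it equals $\Theta_Z(I\zeta)$, and $I\zeta$ has type $(0,2)$ for $-J$. So $\nabla^{0,1}_{-J}$ kills it as well, and it is parallel. For general $z$ it is then a trace-free endomorphism of a simple bundle, so it vanishes. Thus $\Theta_Z$ has type $(1,1)$ for $J$, and symmetrically so does $\Theta_X$. A two-form of type $(1,1)$ for $I$ and $J$ is $SU(2)$-invariant.

The rest is as in \cite[Claim 3.16]{Ver97}. Locally, remove the trace of the curvature by a $U(1)$-connection. For each complex structure, \cite[Theorem 2]{BS} extends the bundle across $S$ to a reflexive sheaf, and the connection is smooth wherever that sheaf is locally free. So the singular set is the same for all complex structures.
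\end{proof}

As $\omega$ varies in an open set, the algebras $\mathfrak{su}(2)$ generate $\mathfrak{so}(H^2(X))$. So $\cQ$ satisfies conditions (ii) and (iii) of Definition \ref{def:kernel}.

\section{Local freeness of the convolution}\label{sec:free}

Put $S_X=\{x\in X:\{x\}\times Z\subset S\}$. The set $S\cap(\{x\}\times Z)$ is trianalytic. By Lemma \ref{lem:tri}, $x$ lies in $S_X$ as soon as this set contains a fiber of $\pi_Z$.

\begin{lemma}\label{lem:depth}
Let $(x,z)\in X\times Z$, and let $y$ run over the points of $Y$ above $(\pi_X(x),\pi_Z(z))$. Suppose that $\bar K_2$ is Cohen--Macaulay at all $(y,z)$. Then $\cQ=\bar K_2\circ\bar K_1$ near $(x,z)$, and $(x,z)\notin S$ if and only if $\bar K_1$ is Cohen--Macaulay at all $(x,y)$. In particular $S\cap(X\times Z')=S_X\times Z'$.
\end{lemma}
\begin{proof}
At these points $\bar K_2$ is flat over $Y$, with Cohen--Macaulay fibers of dimension $n$. So $\bar K_1\otimes\bar K_2$ is $S_2$ of pure dimension $4n$, and its depth is $n+\mathrm{depth}\,\bar K_1$. Its finite direct image is reflexive, hence equal to $\cQ$. For $z\in Z'$, the resulting criterion depends only on $\pi_Z(z)$.
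\end{proof}

The main point is the following.

\begin{proposition}\label{prop:empty}
The set $S_X$ is empty.
\end{proposition}

\subsection{Quantizations}
A \emph{quantization} of a complex manifold is a deformation of $\cO$ over $\C[[h]]$ as an algebroid stack, locally given by a star product. We use three facts.
\begin{itemize}
\item[(Q1)] Duals, and convolutions with proper supports, of coherent complexes are coherent. Both operations commute with reduction modulo $h$ \cite[Chapters 1 and 3]{KS}.
\item[(Q2)] Let $K$ be a coherent sheaf on $U\times V$, with support proper over both factors, which induces an equivalence. For each quantization of $U$, there are a quantization of $V$ and a flat deformation of $K$, and this pair is unique up to isomorphism \cite[Theorem A]{ABP}.
\item[(Q3)] Quantizations are governed by the Hochschild complex. Lifts to the next order are obstructed in $\HH^3$, and are permuted transitively by $\HH^2$ \cite{BGNT}.
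\end{itemize}
By the uniqueness in (Q2), a deformation of $\cO_\Delta$ is an isomorphism of quantizations. Applying (Q2) also to the inverse kernel, which is a shifted sheaf in our case, shows that the deformed kernel is invertible.

The next lemma is a simple relative of the codimension-three theorem of Kashiwara--Vilonen \cite{KV}, proved by the standard Mittag-Leffler argument.

\begin{lemma}\label{lem:ext}
Let $j$ be the inclusion of the complement of a closed analytic subset $\Xi$ of a compact quantized manifold. Let $\bF$ be a coherent $h$-flat module off $\Xi$. Suppose that $\bF/h$ is Cohen--Macaulay of pure dimension at least $\dim\Xi+3$ and extends coherently across $\Xi$. Then $j_*\bF$ is coherent and $h$-flat, and its reduction is a subsheaf of $j_*(\bF/h)$.
\end{lemma}
\begin{proof}
Put $F_a=\bF/h^a$. The sheaves $j_*F_1$ and $R^1j_*F_1$ are coherent \cite{ST}. By induction, so is each $j_*F_a$. The images of the connecting maps $j_*F_a\to R^1j_*F_1$ increase with $a$, so they are constant for $a\ge c$, say.

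Hence for $a\geq c$, any local section of $j_*F_a$ lifts to $j_*F_{a+1}$ after subtracting an element of $h^{a-c}j_*F_c$. It follows that $M_a=\mathrm{im}(j_*F_{a+c}\to j_*F_a)$ is the stable image, and that $0\to M_1\to M_{a+1}\to M_a\to0$ is exact. So $j_*\bF=\varprojlim M_a$ is $h$-flat and $h$-complete, with coherent reduction $M_1$. It is therefore coherent \cite[Chapter 1]{KS}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:empty}}
The use of a formal twistor deformation is inspired by \cite{HMS}.

\emph{Step 1: quantizing $Y$.} Let $h$ be a coordinate at $I$ on the twistor line. By Proposition \ref{prop:curv}, $\cQ$ gives a twisted bundle on the twistor space of $X\times Z$, away from $S$. This extends to a reflexive twisted sheaf $\mathcal R$ by \cite[Theorem 2]{BS}. Again by Proposition \ref{prop:curv}, $\mathcal R$ is not locally free at any point over $S$.

The twist is an exterior product and is trivialized at $h=0$. So completion gives commutative quantizations of $X$ and $Z$, and an $h$-flat kernel $\bQ$ between them.

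By (Q2) we obtain quantizations of $Y_1,Y_2$ and deformations $\bK_1,\bK_2$. The kernel $\bK_2^{-1}\circ\bQ\circ\bK_1^{-1}$ deforms the structure sheaf of the diagonal of $Y_1\cap Y_2$. So it glues the two quantizations. The complement $T$ of $Y_1\cup Y_2$ has codimension at least four. Hence restriction from $Y$ to $Y\setminus T$ is bijective on $\HH^2$ and injective on $\HH^3$. By (Q3), the glued quantization extends to a quantization $\bY$ of $Y$.

The kernels $\bK_1$ on $X'\times Y$ and $\bK_2^{-1}\circ\bQ$ on $(X\setminus S_X)\times Y_2$ now glue. They give a flat deformation $\bF$ of $\bar K_1$ away from
\[\Xi=(S_X\times_{B_1}Y)\cup(X\times_{B_1}T).\]
Off $\Xi$, the sheaf $\bar K_1$ is Cohen--Macaulay of dimension $3n$ by Lemma \ref{lem:depth}, and $\dim\Xi\le3n-3$. Lemma \ref{lem:ext} gives a coherent kernel $\bK=j_*\bF$ on $X\times Y$, with reduction $K^\flat\subset\bar K_1$. We claim that
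\begin{equation}\label{eq:comp}\bK_2\circ\bK=\bQ\quad\text{on }X\times Z'.\end{equation}
Let $i$ be the inclusion of $(X\setminus S_X)\times Z'$. The first higher direct image of $\mathcal R$ across its singular set is coherent \cite{ST}, so its $h$-torsion is locally bounded. This gives $i_*i^*\bQ=\bQ$. The reduction of $\bK_2\circ\bK$ is a subsheaf of $\cQ$, so $\bK_2\circ\bK$ injects into $i_*i^*\bQ$.

For surjectivity, note that $K_2^{-1}$ is a sheaf in degree $-n$ whose support has $n$-dimensional fibers. Hence $\bK_2^{-1}\circ\bQ$ lies in nonpositive degrees, and so maps to $j_*\bF$. Applying $\bK_2$ gives a section of the injection. This proves \eqref{eq:comp}.

\emph{Step 2: integrality.} Let $\bE$ be a coherent $h$-flat $\bY$-module supported on a fiber of $\pi_1$. We claim that the Mukai vector of $\bE/h$ is an \emph{integer} multiple of that of $K_{1,x}$, where $x\in X'$.

First, let $G$ be the reduction of a coherent $h$-flat module on the quantization of $X$ or of $X\times X$. Then $G$ deforms to first order along the twistor direction $u\in H^1(T)$, up to a twist. By semiregularity, $u$ kills the first nonzero component of $\ch(G)$. Since $u$ acts as the raising operator of $\mathfrak{su}(2)_\C$, this class is $SU(2)$-invariant. So the top-dimensional components of the support of $G$ are symplectic.

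Let $\mathbf R$ be the adjoint kernel of $\bK$, with reduction $R^\flat$. The class of the reduction of a bounded coherent complex is the alternating sum of the reductions of its cohomology modules modulo $h$-torsion. Apply this to $\mathbf R\circ\bK$, which is supported on $X\times_{B_1}X$ and deforms $\cO_\Delta$ over $B_1'$. By Lemma \ref{lem:tri}, the class of $R^\flat\circ K^\flat$ is that of $\cO_\Delta$ plus classes of dimension less than $2n$. So it acts unipotently on cohomology.

Thus $R^\flat\colon H^*(Y,\Q)\to H^*(X,\Q)$ is surjective. It is bijective because the dimensions agree. The same reasoning, applied to $\mathbf R\circ\bE$, shows that $R^\flat(\bE/h)$ has the class of an integer multiple of a point. Since $R^\flat(K_{1,x})=\cO_x$, the claim follows.

Call this integer $d(\bE)$. The argument also works over $\C[[h^{1/a}]]$, because the statement on supports follows by restriction of scalars.

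\emph{Step 3: reduction to rank one.} Suppose that $x_0\in S_X$, and let $F=\pi_1^{-1}(\pi_X(x_0))$. Take the categories of coherent modules over $\bY\otimes\C[[h^{1/a}]]$ supported on $F$, invert $h$, and pass to the limit over $a$. The result is an abelian category $\mathcal C$ over the Puiseux field $\Bbbk$, with finite-dimensional $\Hom$ spaces by (Q1).

The function $d$ is additive on $\mathcal C$, and is a positive integer on nonzero objects. So objects have length at most $d$. By Takeuchi's theorem \cite[Theorem 1.9.15]{EGNO}, $\mathcal C$ is the category of finite-dimensional comodules over a pointed coalgebra. In particular, there is an exact faithful functor $\Omega$ to $\Bbbk$-vector spaces with $\dim\Omega(\bE)=\mathrm{length}(\bE)\le d(\bE)$.

There is a second such functor. Choose $z_0\in Z'$ with local coordinates $z$, and let $\mathbb L=\bigcup_a\mathrm{Frac}\,\C[[z,h^{1/a}]]$. Put $\Omega'(\bE)=(\bK_2\circ\bE)_{z_0}\otimes\mathbb L$. This is exact, since $K_2$ is flat over $Y$ and $F$ is finite over $B_2$. It has dimension $r\,d(\bE)$, so it is faithful.

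Let $x=(x_1,\dots,x_{2n})$ be relative coordinates on the twistor space of $X$ which vanish on the horizontal section through $x_0$. The modules $\bE_a=\bK/(x)^a\bK$ are objects of $\mathcal C$ with an action of $A=\Bbbk[[x]]$. Put
\[N=\varprojlim\Omega(\bE_a),\qquad N'=\varprojlim\Omega'(\bE_a).\]
These are finite modules over $A$ and $\mathbb L[[x]]$. By \eqref{eq:comp}, $N'$ is a flat base change of the stalk of $\mathcal R$ at $(x_0,z_0,0)$. So it is reflexive of rank $r$. It is not free, because $\mathcal R$ is singular along the whole locus $x=0$. Moreover
\[\dim_\Bbbk N/(x)^aN\le d(\bE_a)=\tfrac1r\dim_{\mathbb L}N'/(x)^aN',\]
so $N$ has rank at most one.

Let $P$ be a finite complex of finite free $A$-modules. By Artin--Rees, $H_i(P\otimes N)$ vanishes if and only if the inverse system $H_i(P\otimes\bE_a)$ is pro-zero. The same is true of $H_i(P\otimes N')$. Apply this to Koszul complexes. Every regular sequence in $A$ of length at most two is regular on $N'$, hence on $N$. So $N$ is reflexive of rank one over a regular local ring, and is free. But then $x$ is a regular sequence on $N'$, so $N'$ is free. This is a contradiction.\qed

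\subsection{Proof of Theorem \ref{thm:conv}}
By Proposition \ref{prop:empty} and Lemma \ref{lem:depth}, $\bar K_1$ is Cohen--Macaulay on $X\times Y_2$. This holds for every relative kernel, and also with the two fibrations exchanged.

Choose for the moment $Z=Y$, using Proposition \ref{prop:rel} with $\alpha=1$. The statement just proved, applied to the transpose, shows that $\bar K_2$ is Cohen--Macaulay at $(y,z)$ whenever $z\in Y_1$. Suppose that $\bar K_1$ is not Cohen--Macaulay at $(x,y)$. By Lemma \ref{lem:depth}, $(x,z)\in S$ for all $z\in Y_1$ in the fiber of $\pi_2$ through $y$. These points are dense in the fiber, so $x\in S_X$, which is impossible.

Hence all relative kernels of $\pi_1$, and likewise of $\pi_2$, have Cohen--Macaulay extensions. Returning to arbitrary $(Z,K_2)$, Lemma \ref{lem:depth} shows that $\cQ=\bar K_2\circ\bar K_1$ is locally free.

It remains to see that $\bar K_1$ is an equivalence; the case of $\bar K_2$ is symmetric. By \eqref{eq:unit} for $\bar K_2$, the complex $P=R_1\circ\bar K_1$ is a direct summand of a perfect complex on $X\times X$ with derived fibers $\Ext^*(\cQ_{x'},\cQ_x)$, up to shift. The total dimension of these fibers is a sum $c_1+c_2$ of upper semicontinuous functions, with $c_1$ coming from $P$.

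By (V1), the sets $\{c_1+c_2\ge a\}$ are trianalytic. Each component $V$ of the support of $P$ is a component of such a set: take $a$ to be the general value on $V$. So $V$ is symplectic. Since $P$ has amplitude at most $2n$, the intersection theorem gives $\dim V\ge2n$. By Lemma \ref{lem:tri}, $V$ dominates $B_1$, so $V$ is the diagonal.

By the acyclicity lemma, $P$ is then a Cohen--Macaulay sheaf. It has $\cO_\Delta$ as a summand by \eqref{eq:unit}, and equals it generically. So $P=\cO_\Delta$, and $\bar K_1$ is fully faithful. It is an equivalence because the canonical bundles are trivial.\qed

\section{Existence and uniqueness}\label{sec:main}

\subsection{Uniqueness}
For K3 surfaces the next result goes back to Mukai \cite{Muk}, whose proof uses Riemann--Roch. We use (V2) instead. For related work on these moduli spaces, see \cite{Bot,BBMVZ}.

\begin{theorem}\label{thm:unique}
Let $X,Z$ be projective hyperk\"ahler manifolds, and $\omega$ a K\"ahler class on $Z$. Let $\cQ$ be a twisted vector bundle on $X\times Z$ which induces an equivalence and has $\omega$-stable isotropic fibers. Then every $\omega$-stable isotropic twisted bundle $E$ with $b(E)=b(\cQ_x)$ is, up to a line bundle, a fiber of $\cQ$. Consequently $(X,\mathbb P(\cQ))$ is determined by $Z$, $\omega$ and $b(\cQ_x)$.
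\end{theorem}
\begin{proof}
After tensoring $E$ by a line bundle, $E^\vee\otimes\cQ_x$ is untwisted with $c_1=0$. The discriminants of $E$ and $\cQ_x$ are multiples of $c_2(Z)$, so (V2) applies to this bundle. Put $G=R\,\mathrm{pr}_{X*}(E^\vee\otimes\cQ)$. Up to shift, it is dual to the preimage of $E$ under the equivalence. Hence $G\ne0$, and its twisted Chern character is a multiple of the point class.

We have $H^*(G\otimes^L\cO_x)=H^*(Z,E^\vee\otimes\cQ_x)$. By full faithfulness, $\bar\sigma$ acts on this space through some $\beta\in\Ext^2(\cO_x,\cO_x)$.

Let $x$ be a general point of a component of the support of $G$, of codimension $c$. Let $a\le a'$ be the extreme degrees in which $G$ has cohomology sheaves at $x$. These sheaves are Cohen--Macaulay of codimension $c$ at $x$. So the extreme degrees of $H^*(G\otimes^L\cO_x)$ are $a-c$ and $a'$. By (V2), they equal $n-j$ and $n+j$ for some $j$, and $\beta^j$ maps the first isomorphically onto the second.

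Near $x$, the map $G\to\mathcal H^{a'}(G)[-a']$ induces a map of derived fibers which commutes with $\beta$ and is an isomorphism in degree $a'$. Its target vanishes below degree $a'-c$. This forces $a=a'=n+c/2$.

Take $c$ minimal. Then $\pm\ch_c(G)$ is the class of a nonzero effective cycle, so $c=2n$. Thus $a-c=0$, which means that $\Hom(E,\cQ_x)\ne0$. By stability, $E\simeq\cQ_x$.

Given a second such kernel, composing one equivalence with the inverse of the other sends points to points. The composite is therefore given by an isomorphism and a twisted line bundle.
\end{proof}

\subsection{Prescribing the Mukai vector}
Let $\Lambda$ be the lattice of our deformation type, of rank at least five.

\begin{lemma}\label{lem:lattice}
Given $m_0$ and $C$, there is an $m$ with the following property. Every primitive isotropic $v=ke+\lambda+sf\equiv f\pmod m$ with $k>0$ is taken by some $\exp(\mu)$, $\mu\in\Lambda$, to a vector
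\[ke+(\zeta_1+s'\zeta_2)+s'f.\]
Here $\zeta_1,\zeta_2\in m_0\Lambda$ are isotropic with $(\zeta_1,\zeta_2)=k$, and $s'\equiv1\pmod{m_0}$ is prime to $k$. Moreover, $\Q\zeta_1+\Q\zeta_2$ contains no $z\in\Lambda$ with $-C\le q(z)<0$.
\end{lemma}
\begin{proof}
By Meyer's theorem, isotropic vectors span $\Lambda_\Q$. Choose a positive multiple $D$ of $2\,\mathrm{disc}\,\Lambda$ such that $D\Lambda^\vee$ lies in the span of the isotropic vectors of $\Lambda$. Call a prime \emph{small} if it is at most $\max(C,D)$. By quadratic reciprocity and Dirichlet's theorem, there is a prime $p_0$ modulo which all small primes are nonzero squares and $-1$ is not a square. Put $m=m_0Dp_0$.

The isometry $\exp(\mu)$ preserves the congruence modulo $m$, and changes $s$ by $(\lambda,\mu)$ modulo $k$. Since $v$ is primitive and $D\mid m$, we may assume that $s$ is prime to $k$. Let $c$ be the largest integer dividing both $k$ and $\lambda$. From $q(\lambda)=2ks$ we get $k=c^2\kappa$ with $\kappa\in\Z_{>0}$. A further $\exp(\mu)$ with $\mu\in k\Lambda$ makes $\lambda_0=\lambda/c$ primitive. Put $t=c/m_0$, which is a multiple of $Dp_0$.

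We claim that there is an isotropic $\xi\in\Lambda$ with $(\xi,\lambda_0)=t\kappa$, such that $\xi$ and $\lambda_0$ are independent modulo every prime $p\nmid D$. The two equations define the affine quadric $q(w)=-(t\kappa)^2/q(\lambda_0)$ in $\lambda_0^\perp$, which is indefinite of rank at least four. Such a quadric satisfies the Hasse principle and strong approximation. Independence is automatic for $p\nmid k$. So it suffices to solve the problem over each $\Z_p$.

For $p\mid D$, the choice of $D$ gives an isotropic $\xi$ such that $(\xi,\lambda_0)$ divides $D$ in $\Z_p$, and we rescale it. For $p\nmid D$, there are orthogonal hyperbolic pairs $e_1,f_1$ and $e_2,f_2$ with $\lambda_0=e_1+\kappa sf_1$, and we take $\xi=t\kappa f_1+e_2$. This proves the claim.

Put $s'=s$, $\zeta_2=m_0\xi$ and $\zeta_1=\lambda-s\zeta_2$. Only the last assertion remains to be checked. Such a $z$ has the form $x\lambda_0+y\xi$ with $x,y\in\Z[1/D]$, and
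\[q(z)=2\kappa x(xs+yt).\]
So all prime factors of $\kappa$ are small, and $q(z)\equiv2\kappa x^2$ is a square modulo $p_0$. But $-q(z)$ is a product of small primes, so $q(z)$ is not a square modulo $p_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The integer $d$ of Section \ref{sec:rel} is a deformation invariant of $(Y,\eta)$, since the fibration deforms with $\eta$ \cite{Mat}. The monodromy group has finitely many orbits of primitive isotropic vectors. So by the Torelli and SYZ theorems, $d$ takes finitely many values. Let $m_0$ be divisible by all values of $2d$ and by the denominator of $r_0$. Let $C$ be the bound on MBM classes, and take $m$ from Lemma \ref{lem:lattice}.

Mark $Z$. Applying $\exp(\mu)$ does not change $\lambda/k$ modulo $\Lambda$, so we may assume that $v=ke+\zeta_1+s\zeta_2+sf$ as in the lemma. Choose $Y$ in the same component of the marked moduli space, with $\NS(Y)_\Q=\Q\zeta_1+\Q\zeta_2$. It is projective and has no MBM classes. By the SYZ theorem, it has two Lagrangian fibrations, with $\zeta_i=\gamma_i\eta_i$ and $m_0\mid\gamma_i$.

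Apply Proposition \ref{prop:rel} with $L=\eta_1+\eta_2$. For $\pi_1$ take $(\alpha,\gamma)=(s,\gamma_1)$, which is allowed since $\gamma_1(L,\eta_1)$ divides $k$. For $\pi_2$ take $(1,\gamma_2)$. By Theorem \ref{thm:conv}, we obtain equivalences
\[\bar K_1\colon\Db(X)\to\Db(Y),\qquad\bar K_2\colon\Db(Y)\to\Db(Y),\]
whose convolution $\cQ$ is a hyperholomorphic kernel. Let $g_1,g_2$ be the induced similitudes. Then $g_1(f)$ is proportional to $sf+\zeta_1$.

We compute $g_2$. Its kernel has fibers with $\chi=\pm1$, so we may normalize it so that its direct image on the source has trivial determinant. On $F\times F$, for a smooth fiber $F$, it is then the pullback of $E_o$ by the difference map. Hence it fixes $\cO_F$ up to shift.

Scale $g_2$ so that $g_2(\eta_2)=\eta_2$. Since $\chi=\pm1$, we get $g_2(f)=\pm(f+\zeta_2)$. Now $g_2$ commutes with $\exp(\eta_2)$ and has positive multiplier. So the sign is $+$ and $g_2$ is an isometry. An isometry of $\langle e,f,\eta_1,\eta_2\rangle$ which fixes $f$ and $\eta_2$ has the form $\exp(c\eta_2)$. On this space we therefore have $g_2=\exp(c\eta_2)\circ u$ for some $c\in\Q$, where
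\[u(e)=e,\qquad u(x)=x+(x,\zeta_2)e\quad(x\in\NS(Y)),\qquad u(f)=f+\zeta_2.\]
Evaluating on $e+r_0f$ shows that $\bar K_2(\cO_Y)$ has rank $\pm1$ and first Chern class $\pm(c+r_0\gamma_2)\eta_2$. So $c\in\Z$.

Since $u(sf+\zeta_1)=v$, we conclude that $b(\cQ_x)=\lambda/k$. Proposition \ref{prop:deform} moves $\cQ$ from $Y$ to $Z$, which proves (i). Part (ii) follows from Theorem \ref{thm:unique}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Comparison with Markman's bundle}\label{sec:markman}
\begin{proof}[Proof of Theorem \ref{thm:markman}]
Let $\cQ$ on $X\times Z$ be the bundle of \cite{HS}. Its fibers are isotropic, and they are stable for an open set of K\"ahler classes \cite[Corollary 2.11, Lemma 5.7 and the proof of Theorem 5.8]{HS}. We compute their twisting class. Let $\Lambda=H^2(Z,\Z)$, and let $\delta/2$ denote the unique element of order two in $\Lambda^\vee/\Lambda$.

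Here $Z$ is the moduli space with Mukai vector $(0,H,1-n)$ on a K3 surface of Picard rank one. For $\eta=\eta_Z$, this gives $(\eta,\NS(Z))=2\Z$ and $\eta^\perp=\Z\eta\oplus P$, where $P$ is the primitive cohomology of the surface.

By \cite[Construction 5.1]{HS}, the parallel transport of $\eta_1$ to $Z$ is $k\mu+w$. Here $\mu\in\Lambda$ satisfies $(\mu,\eta)=1$, and $w$ is isotropic of divisibility one in $\eta^\perp$. Let $\mu_P,w_P$ be the projections to $P_\Q$. Then $w_P\in P$ is isotropic of divisibility one. The class $\mu_P$ has order two in $P^\vee/P\simeq\Z/(2n-2)$, because $(\eta,\NS(Z))=2\Z$. In particular $q(\mu_P)\equiv(n-1)/2$ modulo $\Z$.

By \cite[Propositions 2.10, 4.1 and 4.5]{HS}, the image of $f$ under the equivalence is proportional to
\[ke-k\tfrac{n+1}2\eta\pm(k\mu_P+w_P)\quad\text{modulo }\Q f.\]
The class $\mu_P+\frac{n+1}2\eta$ pairs integrally with $\mu$, $\eta$ and $P$, which generate $\Lambda$. It has order two modulo $\Lambda$, so it represents $\delta/2$. Hence
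\[b(\cQ_x)=\delta/2\pm w_P/k.\]

Now let $\mathcal U$ be the universal bundle for a Mukai vector $(k,H',s)$ on a K3 surface $\Sigma$ with Picard group $\Z H'$, where $H'^2=2ks$ and $\gcd(k,s)=1$. Then $\mathcal U^{[n]}$ is a hyperholomorphic kernel, and its fibers on $\Sigma^{[n]}$ have twisting class $H'/k-\delta/2$; see \cite{Mar24} and the summary in \cite[Sections 1.4 and 2.3]{MSYZ}.

Modulo $k$, the class $H'$ is congruent to an isotropic vector of divisibility one. By Eichler's criterion, such vectors form a single monodromy orbit. So some parallel transport from $\Sigma^{[n]}$ to $Z$ matches the two twisting classes. By Proposition \ref{prop:deform}, $\mathcal U^{[n]}$ deforms to a kernel on some $X_1\times Z$, whose fibers are stable for a generic K\"ahler class for which those of $\cQ$ are stable. Theorem \ref{thm:unique} identifies this kernel with $\cQ$, up to a twisted line bundle.
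\end{proof}

\subsection{Arithmeticity of the group of autoequivalences}\label{sec:arith}
\begin{proof}[Proof of Theorem \ref{thm:arith}]
We consider similitudes up to scalars, and fix a component of the marked moduli space containing $Z$. The elements of $\mathfrak{so}(\widetilde H)$ which preserve the Mukai vectors of topological K-theory form a lattice. Let $\Gamma$ be the arithmetic group of similitudes preserving this lattice. It contains the similitudes induced by equivalences, the monodromy group, and $\exp(\Lambda)$. The last two generate a finite index subgroup $P$ of the stabilizer $\Gamma_f$ of $\Q f$.

Put $N=\Z e\oplus\NS(Z)\oplus\Z f$. Let $\Gamma_0\subset O(N)$ be a finite index subgroup whose elements, extended by the identity on the transcendental lattice, lie in $\Gamma$ and are congruent to $1$ modulo $m$. The transcendental lattice has finitely many Hodge isometries. So $\Gamma_0$ has finite index both in the Hodge isometries of $\widetilde H(Z,\Z)$ and in the Hodge elements of $\Gamma$. Let $G\subset\Gamma_0$ consist of the elements induced by autoequivalences. We must show that $G$ has finite index.

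Let $\Gamma_0^+$ be the set of $\gamma\in\Gamma_0$ such that $v=\gamma f$ has positive $e$-coefficient. It is nonempty. For such a $v$, Theorem \ref{thm:main} gives an equivalence $\Db(X_v,\alpha_v)\simeq\Db(Z)$; it is untwisted on $Z$ because $v$ is algebraic. Its kernel is a deformation of an untwisted one. So, for a suitable B-field, it induces some $g_v\in\Gamma$ with $g_v(f)\in\Q v$. Tensoring by line bundles on $X_v$ shows that $G$ contains a lattice in the unipotent radical $U_v$ of the stabilizer of $\Q v$ in $SO(N)$. Likewise, $G$ contains a lattice in $U_f$.

Suppose that $\NS(Z)$ has rank at least three, or is anisotropic of rank two. Then $SO(N)$ is almost $\Q$-simple of real rank two. By the theorem of Raghunathan--Venkataramana (see \cite{BeM}), a subgroup of an arithmetic group of this kind which contains lattices in two opposite horospherical $\Q$-subgroups has finite index. This applies to $U_f$ and $U_v$.

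In the remaining cases, $\NS(Z)$ has rank one or is isotropic of rank two, and the same is true of each $\NS(X_v)$. Such a lattice has a finite isometry group, and finitely many vectors of bounded nonzero square. Hence only finitely many marked manifolds in our component share the period of $X_v$. We have $g_v\in\gamma\Gamma_f$, and $\gamma$ fixes $\sigma_Z$. So the twisted period $\C g_v^{-1}(\sigma_Z)$ of $(X_v,\alpha_v)$ lies in one of finitely many $P$-orbits. It follows that the pairs $(X_v,\alpha_v)$ fall into finitely many isomorphism classes.

Therefore $G$ has finitely many orbits on the lines $\Q v$. The stabilizer of $\Q v$ in $\Gamma_0$ is virtually contained in $U_v$, so it meets $G$ in a subgroup of finite index. Thus $\Gamma_0^+$ lies in finitely many cosets $G\gamma$.

It remains to cover $\Gamma_0$ by finitely many sets $\Gamma_0^+h_j^{-1}$. We need $h_j\in\Gamma_0$ such that each $\gamma$ satisfies $(h_jf,\gamma^{-1}f)<0$ for some $j$.

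In rank one, we may assume that $\Gamma_0$ preserves each half of the light cone of $N$. Then any two elements with $h_1f\ne h_2f$ will do.

In rank two, let $\eta\in\NS(Z)$ be nonzero and isotropic. The orbit $\Gamma_0f$ contains $f+t\eta$ for all $t$ in a nonzero ideal of $\Z$. So the closed convex cone it spans contains the line $\mathbb R\eta$. As $\Gamma_0$ acts irreducibly, this cone is all of $N_{\mathbb R}$. Finitely many vectors $h_jf$ then span $N_{\mathbb R}$ as a cone, and these have the required property.
\end{proof}

\end{document}
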